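\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\nn}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[The $\phi^4_3$ model on Voronoi lattices]{Continuum limit of the $\phi^4_3$ model on Voronoi lattices of point clouds on manifolds}
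\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the lattice $\phi^4$ model on a finite point cloud in a closed Riemannian manifold $\nn$ of dimension two or three. Its kinetic term is the Dirichlet form of the Voronoi finite volume scheme. The mass at each site is corrected by the one-loop and two-loop diagrams of the lattice itself. Actions of this kind are used in physics to simulate quantum fields on curved spaces, where their convergence rests on perturbation theory and numerical tests. We prove that, for every positive coupling, the lattice measure converges to a non-Gaussian continuum measure as the covering radius $h$ tends to zero, with an error $O(h^c)$. The limit does not depend on the point clouds, and on the flat three-torus it is the classical $\Phi^4_3$ measure. No separation, shape regularity or stationarity is assumed. The main step shows that the ultraviolet cutoff can be removed uniformly over all finite reversible Markov chains with bounded total mass and heat kernel at most $Ct^{-3/2}$.
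\end{abstract}

\keywords{Constructive field theory, random lattice, quantum finite elements, Voronoi tessellation, finite volume scheme, Bou\'e--Dupuis formula}

\maketitle

\section{Introduction}

\subsection{Problem set up and main goal}
Let $\nn$ be a smooth closed connected Riemannian manifold of dimension $d\in\{2,3\}$. Fix $\lambda>0$ and a Lipschitz function $b$ on $\nn$. The Euclidean $\phi^4$ field on $\nn$ has the formal density
\[
\exp\Big(-\int_\nn \big(\tfrac12|\nabla\phi|^2+\tfrac12\phi^2+\lambda\phi^4+b\phi^2\big)\Big).
\]
A typical field is a distribution, so the density must be regularized and the mass renormalized. The difficult case is $d=3$. On the flat torus the measure goes back to Glimm and Jaffe \cite{GJ} and Feldman \cite{Fe}. Its approximation by cubic lattices was studied in \cite{Pa,BFS,HM,GH}.

A curved manifold carries no cubic lattice. Instead one chooses points $\{y_i\}_{i=1}^n\subset\nn$ and forms their Voronoi cells $C_i$ and faces $\Gamma_{ij}=C_i\cap C_j$. With $d_{ij}$ the distance from $y_i$ to $y_j$, the natural masses and conductances are
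\begin{equation}\label{weights}
m_i=|C_i|,\qquad w_{ij}=|\Gamma_{ij}|/d_{ij}.
\end{equation}
Christ, Friedberg and Lee \cite{CFL1,CFL2} introduced these weights into field theory in 1982, for random points in flat space. On an irregular lattice the divergent diagrams vary from site to site. Brower, Fleming and their collaborators proposed to cancel them by site-dependent counterterms. They called the method \emph{quantum finite elements} and tested it on $S^2$ and $\bR\times S^2$ \cite{B18,B21}. With Voronoi weights, this prescription gives the probability measure
\begin{equation}\label{lattice}
\nu_n(\mathrm d\phi)\propto\exp\Big(-\frac12\sum_{i<j}w_{ij}(\phi_i-\phi_j)^2-\sum_i m_i\big[\lambda\phi_i^4+(\tfrac12+b(y_i)+r_i)\phi_i^2\big]\Big)\prod_i\mathrm d\phi_i,
\end{equation}
where
\begin{equation}\label{counter}
r_i=-6\lambda G_{ii}+48\lambda^2\sum_j G_{ij}^3m_j .
\end{equation}
Here $G$ is the inverse of the matrix of the quadratic form $\sum_{i<j}w_{ij}(u_i-u_j)^2+\sum_im_iu_i^2$.

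The problem is whether \eqref{lattice} has a continuum limit that is independent of the points. To our knowledge this has remained open for $d=3$, even on the flat torus and at small coupling. The lattice results cited above use translation invariance. Continuum theories on closed three-manifolds were obtained from stochastic PDEs by Bailleul, Dang, Ferdinand and T\^o \cite{BDFT} and by Hairer and Singh \cite{HS1}, and periodically oscillating coefficients are treated in \cite{HS2}. These works do not cover irregular lattices. For Voronoi networks in dimension three, there are scaling limits for the random walk \cite{BRG} and for clusters of the free field \cite[Remark 1.2]{CD}. Bou-Rabee and Gwynne \cite{BRG} ask about other models of statistical mechanics on such tilings.

Our goal is to solve this problem for all point clouds and all $\lambda>0$. Suppose that every point of $\nn$ lies within distance $h$ of the cloud. Theorem \ref{main} provides a non-Gaussian measure $\nu$, depending only on $(\nn,\lambda,b)$, such that
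\[
\Big|\log\int e^{\int_\nn g\phi}\ud\nu_n-\log\int e^{\int_\nn g\phi}\ud\nu\Big|\le Ch^{c}
\]
for every smooth $g$. The exponent $c>0$ is absolute, and $C$ does not depend on the cloud. The measure $\nu$ is also the limit of the heat kernel regularization on $\nn$, which involves no lattice.

\subsection{Main difficulties and method of proof}
The cells may be arbitrarily thin, and their sizes may vary without bound. There is no Fourier transform, and the Schauder and commutator estimates used for $\Phi^4_3$ are not available. We need an argument that uses only properties shared by all Voronoi lattices.

We take these properties from the work of Gao, Liu and Wu \cite{GLW} on Fokker--Planck equations. They read the scheme with weights \eqref{weights} as a reversible Markov chain on the point cloud. They prove its convergence by writing the truncation error as an antisymmetric flux, which is absorbed by the discrete energy; see \cite{EGH} for the Euclidean version. For us, the Markov property and a discrete Sobolev inequality, proved as in \cite{CGH}, bound the heat kernel by $Ct^{-3/2}$. The flux argument gives convergence of the Green operator. This settles the problem when the field is smoothed by the heat semigroup for a fixed time $\eps$.

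The main difficulty is to let $\eps\to0$ uniformly over the lattices. We use the variational method of Barashkov and Gubinelli \cite{BG}. The control formulation, the completion of the square and the subtraction of the cubic tree are their ideas. Their proof relies on paraproducts on the torus. Three changes make the heat kernel bound sufficient.
\begin{enumerate}[(i)]
\item We split the Wick square into a martingale with a deterministic pointwise bound and a convergent remainder. The change of control then becomes a linear ODE with an integrable coefficient.
\item We estimate the renormalized quadratic term as a random quadratic form. This takes the place of the commutator estimates.
\item We compare neighboring cutoffs by using pointwise moments of the optimally controlled field. This replaces $\Gamma$-convergence and gives a uniform rate.
\end{enumerate}

Section \ref{sec2} collects the known tools. Section \ref{sec3} proves the convergence theorem, and Section \ref{sec4} applies it to three families of lattices. The geometric lemma and the Gaussian estimates are proved in the appendices. Table \ref{notations} lists the main symbols.

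\begin{table}[ht]
\caption{Main notations.}\label{notations}
\begin{tabular}{|l|l|}
\hline Symbol & Meaning\\ \hline\hline
$C_i$, $\Gamma_{ij}$, $h$ & Voronoi cells, Voronoi faces, mesh parameter\\
$A$, $P_t=e^{-tA}$ & One minus the Laplacian, and its semigroup\\
$G_s$, $j_s=J_s^2$ & Covariance with cutoff $s$, and its rate of change\\
$W_s$, $W_s^{:k:}$ & Gaussian field with covariance $G_s$, and its Wick powers\\
$\beta_s$ & Two-loop mass counterterm\\
$\nu_\eps$, $\cL_\eps$ & Interacting measure with cutoff $\eps$, and its Laplace transform\\
$M_s$, $N_s$ & The two parts of $W_s^{:2:}$\\
$u$, $\ell$ & The control and the renormalized control\\
$Z_s=K_s-Y_s$ & Shift of the field, with regular part $K_s$\\
$\Xi$ & A random constant with bounded moments of all orders\\
$a$ & The exponent $1/200$\\ \hline
\end{tabular}
\end{table}

\section{Review of heat kernel bounds and the variational formula}\label{sec2}

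A \emph{network} is a finite set $\cS$ with masses $m_x>0$ and symmetric conductances $w_{xy}\ge0$. Integrals, kernels, the norms $\|\cdot\|_q$ and the inner product $\la\cdot,\cdot\ra$ all refer to the measure $m$. Define the self-adjoint operator $A$ by
\[
\la u,Au\ra=\tfrac12\sum_{x,y}w_{xy}(u_x-u_y)^2+\|u\|_2^2,
\]
and put $\|u\|_{H^\sigma}=\|A^{\sigma/2}u\|_2$. The operator $1-A$ generates a reversible Markov chain. Hence $P_t=e^{-tA}$ has a symmetric nonnegative kernel with $\int P_t(x,y)\ud y=e^{-t}$.

\begin{assumption}\label{heat}
For some $\Lambda\ge1$, the network, the coupling $\lambda$ and the function $b:\cS\to\bR$ satisfy
\[
m(\cS)\le\Lambda,\qquad P_t(x,y)\le\Lambda t^{-3/2}\ \ (t>0),\qquad \Lambda^{-1}\le\lambda\le\Lambda,\qquad\|b\|_\infty\le\Lambda .
\]
\end{assumption}

Under this assumption, constants $C$ depend only on $\Lambda$. The letter $c$ denotes a positive absolute exponent. Both may change from line to line. We will check the kernel bound by the following theorem.

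\begin{thm}[Varopoulos \cite{Va}; see {\cite[Section 2.4]{Da}}]\label{varo}
If $\|u\|_6^2\le C_0\la u,Au\ra$ for all $u$, then $P_t(x,y)\le C_1t^{-3/2}$ for all $t>0$, where $C_1$ depends only on $C_0$.
\end{thm}

We decompose $A^{-1}$ into scales. Set
\[
j_s=P_s\ \ (0<s\le1),\qquad j_s=\int_1^\infty P_t\ud t\ \ (1<s\le2),\qquad J_s=j_s^{1/2},\qquad G_s=\int_s^2j_r\ud r.
\]
Then $G_s=A^{-1}P_s$ for $0\le s\le1$. Throughout the paper $a=1/200$.

\begin{lem}\label{basic}
Under Assumption \ref{heat}, the following hold for $0<s\le2$ and $0\le\sigma\le1$.
\begin{enumerate}[(i)]
\item $j_s$ is a contraction on every $L^q$. Moreover, $\|J_sf\|_\infty\le Cs^{-3/4}\|f\|_2$ and $\|J_sf\|_{H^\sigma}\le Cs^{-\sigma/2}\|f\|_2$.
\item $0\le G_s(x,y)\le Cs^{-1/2}$. For $k=2,3,4,5$, the integral $\int G_s(x,y)^k\ud y$ is at most $C$, $Cs^{-a}$, $Cs^{-1/2}$, $Cs^{-1}$, respectively.
\item $A$ has at most $CR^{3/2}$ eigenvalues in $[1,R]$. The corresponding normalized eigenfunctions are bounded by $CR^{3/4}$.
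\item $\|f\|_{9/2}\le C\|f\|_{H^{9/10}}$.
\item $\iint j_s(x,y)|f(x)-f(y)|^2\ud x\ud y\le4s^\sigma\|f\|_{H^\sigma}^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel $j_s$ is symmetric and nonnegative, has row integrals at most one, and is bounded by $Cs^{-3/2}$. This and the spectral theorem give (i). They also give $\|j_r(x,\cdot)\|_k\le Cr^{-\frac32(1-1/k)}$, and integration in $r$ gives (ii). For (iii), the kernel of the spectral projection on $[1,R]$ is at most $eP_{1/R}(x,x)$ on the diagonal. For (iv), write $A^{-9/20}$ as a multiple of $\int_0^\infty t^{9/20-1}P_t\ud t$. Then use $\|P_t\|_{2\to9/2}\le Ct^{-5/12}e^{-t/2}$ and $5/12<9/20$. The left side of (v) is at most $2\la f,(1-P_s)f\ra$ if $s\le1$, and at most $4\|f\|_2^2$ otherwise.
\end{proof}

\begin{defn}[Measure with cutoff]\label{cutoff}
Let $\beta_s(x)=48\lambda^2\int G_s(x,y)^3\ud y$. For $0\le\eps\le1$, put $v(x)=G_\eps(x,x)$ and
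\[
V_\eps(\phi)=\int\big[\lambda(\phi^4-6v\phi^2+3v^2)+(\beta_\eps+b)(\phi^2-v)\big].
\]
Let $\nu_\eps$ be the centered Gaussian measure with covariance $G_\eps$, weighted by $e^{-V_\eps}$ and normalized. Its Laplace transform is $\cL_\eps(g)=\int e^{\la g,\phi\ra}\ud\nu_\eps$.

For $\eps>0$ the same formulas make sense on $\nn$, with $A=1-\Delta$ and the Riemannian volume. They define $\nu^\nn_\eps$ and $\cL^\nn_\eps$.
\end{defn}

On a network, $\nu_0$ has exactly the form \eqref{lattice}--\eqref{counter}. Since $\cS$ is finite, dominated convergence gives $\cL_\eps(g)\to\cL_0(g)$ as $\eps\to0$.

We treat the scale $s$ as a time that runs \emph{downward} from $2$ to $0$. A dot means $-\partial_s$. Let $B$ be a standard Brownian motion in $L^2(m)$ in this time. Its filtration $\cF_s$ grows as $s$ decreases. The field $W_s=\int_s^2J_r\ud B_r$ has covariance $G_s$, and its Wick powers $W_s^{:k:}(x)$ are martingales starting from zero.

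We use Wick's theorem and Nelson's hypercontractivity \cite{Ja}. The latter says that a polynomial $F$ of degree at most $k$ in Gaussian variables, with values in a Hilbert space, satisfies
\begin{equation}\label{hyper}
\|F\|_{L^q(\bP)}\le(q-1)^{k/2}\|F\|_{L^2(\bP)},\qquad q\ge2.
\end{equation}

A \emph{control} on $[\eps,2]$ is a progressively measurable process $u$ with $\bE\int_\eps^2\|u_s\|_2^2\ud s<\infty$. It defines the shift and the controlled field
\[
Z_s=\int_s^2J_ru_r\ud r,\qquad\Phi_s=W_s+Z_s .
\]

\begin{thm}[F\"ollmer \cite{Fo}, Bou\'e--Dupuis \cite{BD}; see \cite{Le}]\label{BDthm}
Let $U$ be a polynomial on $\bR^{\cS}$ with $\liminf_{|\phi|\to\infty}U(\phi)/|\phi|^4>0$. Then
\[
-\log\bE e^{-U(W_\eps)}=\min_u\bE\Big[U(\Phi_\eps)+\frac12\int_\eps^2\|u_s\|_2^2\ud s\Big].
\]
There is a minimizer for which the law of $(\Phi_s)_{\eps\le s\le2}$ is the law of $(W_s)_{\eps\le s\le2}$ weighted by $e^{-U(W_\eps)}$ and normalized.
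\end{thm}

We call this minimizer the \emph{optimal control}. It is the feedback $u_s=J_s\nabla\log f_s(\Phi_s)$, where $f_s(\phi)=\bE e^{-U(\phi+W_\eps-W_s)}$. The feedback is locally Lipschitz, so the weak solution given by Girsanov's theorem is a strong solution.

\section{Continuum limit of the lattice model on $\nn$}\label{sec3}

Sections \ref{sec31} and \ref{sec32} concern the Voronoi lattice, and their constants depend on $\nn$. Sections \ref{sec33} and \ref{sec34} concern any network satisfying Assumption \ref{heat}. The two parts are combined in Section \ref{sec35}.

\subsection{The Voronoi tessellation and its Markov chain}\label{sec31}
For distinct points $y_1,\dots,y_n\in\nn$, let
\[
C_i=\{y\in\nn:\ d_\nn(y,y_i)\le d_\nn(y,y_j)\text{ for all }j\}.
\]
We write $|C_i|$ for its volume. For $i\ne j$, $|\Gamma_{ij}|$ is the $(d-1)$-dimensional measure of $\Gamma_{ij}=C_i\cap C_j$. The Voronoi energy is
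\[
\cE(u)=\sum_{i<j}\frac{|\Gamma_{ij}|}{d_{ij}}(u_i-u_j)^2.
\]
A vector $(u_i)$ is identified with the function equal to $u_i$ on $C_i$. In practice the weights \eqref{weights} are computed only approximately, and we allow for this.

\begin{assumption}\label{cloud}
The number $h$ is at most a small constant $h_0(\nn)$, and every point of $\nn$ is within distance $h$ of some $y_i$. The masses $m_i$ and the symmetric conductances $w_{ij}\ge0$ satisfy
\[
\big|m_i-|C_i|\big|\le h|C_i|,\qquad\Big|\sum_{i<j}w_{ij}(u_i-u_j)^2-\cE(u)\Big|\le h\,\cE(u)\quad\text{for all }u.
\]
\end{assumption}

For the exact weights \eqref{weights}, this is only a condition on the covering radius. The next lemma contains all the geometry we need. Its proof is in Appendix \ref{appA}.

\begin{lem}\label{geom}
Under Assumption \ref{cloud}, each $C_i$ has finite perimeter. Up to null sets, its boundary is the disjoint union of the faces $\Gamma_{ij}$, and the outward normals satisfy $\mathbf n_{ij}=-\mathbf n_{ji}$. Moreover,
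\begin{equation}\label{diamond}
\sum_jd_{ij}|\Gamma_{ij}|\le C|C_i|.
\end{equation}
For $\psi\in C^2(\nn)$ and almost every $y\in\Gamma_{ij}$,
\begin{equation}\label{normal}
\Big|\mathbf n_{ij}\cdot\nabla\psi(y)-\frac{\psi(y_j)-\psi(y_i)}{d_{ij}}\Big|\le Ch\|\psi\|_{C^2}.
\end{equation}
\end{lem}

In particular, the total variation of a lattice function is $\|Du\|=\sum_{i<j}|\Gamma_{ij}||u_i-u_j|$.

\begin{prop}\label{sobolev}
Under Assumption \ref{cloud},
\begin{equation}\label{sob}
\|Du\|^2+\|u\|_6^2\le C\la u,Au\ra .
\end{equation}
Consequently the lattice satisfies Assumption \ref{heat}, with $\Lambda$ depending only on $\nn$, $\lambda$ and $b$.
\end{prop}

\begin{proof}
We may assume that the weights are exact. The Cauchy--Schwarz inequality and \eqref{diamond} give $\|Du\|\le C\cE(u)^{1/2}$ and
\[
\|D(u^4)\|\le4\sum_{i<j}|\Gamma_{ij}|\big(|u_i|^3+|u_j|^3\big)|u_i-u_j|\le C\|u\|_6^3\,\cE(u)^{1/2}.
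\]
Since $d\le3$, the space $BV(\nn)$ embeds in $L^{3/2}(\nn)$. Therefore
\[
\|u\|_6^4=\|u^4\|_{3/2}\le C\big(\|D(u^4)\|+\|u\|_4^4\big)\le C\|u\|_6^3\big(\cE(u)^{1/2}+\|u\|_2\big).
\]
This proves \eqref{sob}. The last claim follows from Theorem \ref{varo}.
\end{proof}

\subsection{Truncation error and convergence at a fixed cutoff}\label{sec32}
Define an isometry $\iota:L^2(m)\to L^2(\nn)$ by $\iota u=(m_i/|C_i|)^{1/2}u_i$ on $C_i$. We compare the operators $\cG_n=\iota A^{-1}\iota^*$ and $\cG=(1-\Delta)^{-1}$ in the Hilbert--Schmidt norm.

\begin{prop}\label{green}
Under Assumption \ref{cloud}, $\|\cG_n-\cG\|_{HS}\le Ch^{1/24}$.
\end{prop}

\begin{proof}
We first bound the operator norm. On $C_i\times C_j$, the kernel of $\cG_n$ is $(m_i/|C_i|)^{1/2}G_{ij}(m_j/|C_j|)^{1/2}$. As a quadratic form, the matrix $G$ is within a factor $1\pm Ch$ of its value for the exact weights. Passing to exact weights thus changes $\cG_n$ by $O(h)$ in operator norm. For this step we may therefore assume \eqref{weights}.

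Let $f$ be smooth, $\psi=\cG f$ and $e_i=(\cG_nf)_i-\psi(y_i)$. Integrating $f=\psi-\Delta\psi$ over $C_i$ gives
\[
m_i(Ae)_i=\sum_j\eta_{ij}+\int_{C_i}(\psi-\psi(y_i)),\qquad
\eta_{ij}=w_{ij}\big(\psi(y_j)-\psi(y_i)\big)-\int_{\Gamma_{ij}}\mathbf n_{ij}\cdot\nabla\psi .
\]
The flux error $\eta_{ij}$ is antisymmetric, and $|\eta_{ij}|\le Ch|\Gamma_{ij}|\|\psi\|_{C^2}$ by \eqref{normal}. As in \cite{GLW}, we multiply by $e_i$ and sum by parts. Using \eqref{sob},
\[
\la e,Ae\ra\le Ch\|\psi\|_{C^2}\big(\|De\|+\|e\|_1\big)\le Ch\|\psi\|_{C^2}\la e,Ae\ra^{1/2}.
\]
Since $H^4(\nn)\subset C^2(\nn)$, it follows that $\|(\cG_n-\cG)f\|_2\le Ch\|f\|_{H^2(\nn)}$. Let $R\ge2$, and let $\Pi$ be the spectral projection of $1-\Delta$ on $[1,R]$. We have shown that $\|(\cG_n-\cG)\Pi\|\le ChR$.

Now let $\|f\|_2\le1$ and $v=\cG_nf$, so that $\la v,Av\ra\le1$. For $t\le1$, the standard bound $\|\nabla e^{t\Delta}\|_{\infty\to\infty}\le Ct^{-1/2}$ implies by duality that $\|v-e^{t\Delta}v\|_1\le Ct^{1/2}\|Dv\|$. Interpolating with the $L^6$ bound in \eqref{sob} gives $\|v-e^{t\Delta}v\|_2\le Ct^{1/5}$. With $t=1/R$, this yields
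\[
\|\cG_n(1-\Pi)\|=\|(1-\Pi)\cG_n\|\le CR^{-1/5}.
\]
Also $\|\cG(1-\Pi)\|\le R^{-1}$. The choice $R=h^{-5/6}$ gives $\|\cG_n-\cG\|\le Ch^{1/6}$.

By Lemma \ref{basic}(iii) and Weyl's law, the $k$th singular value of $\cG_n-\cG$ is also at most $Ck^{-2/3}$. Hence $\|\cG_n-\cG\|_{HS}^2\le C\sum_k\min(h^{1/3},k^{-4/3})\le Ch^{1/12}$.
\end{proof}

For $g\in L^2(\nn)$, let $\cL^n_\eps(g)$ be the expectation of $\exp(\int_\nn g\phi)$ under the lattice measure with cutoff $\eps$. It equals $\cL_\eps(g^n)$, where $g^n_i=m_i^{-1}\int_{C_i}g$ and $\|g^n\|_2\le2\|g\|_2$.

\begin{prop}\label{fixed}
Under Assumption \ref{cloud}, for $0<\eps\le1$,
\[
|\log\cL^n_\eps(g)-\log\cL^\nn_\eps(g)|\le C\eps^{-5}h^{1/24}.
\]
The constant depends only on $\nn$, $\lambda$, $b$ and an upper bound for $\|g\|_2$.
\end{prop}

\begin{proof}
Let $F(r)=r^{1/2}e^{-\eps/(2r)}$ and $F(0)=0$. This function has Lipschitz constant at most $C\eps^{-1/2}$. Given a white noise $\omega$ on $\nn$, define $\phi=F(\cG)\omega$, and define $\phi^n$ by $\iota\phi^n=F(\cG_n)\omega$. These are the two Gaussian fields with cutoff $\eps$. If $(r_k,f_k)$ and $(r'_l,f'_l)$ are orthonormal eigenbases of $\cG_n$ and $\cG$, then
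\[
\|F(\cG_n)-F(\cG)\|_{HS}^2=\sum_{k,l}|F(r_k)-F(r'_l)|^2\la f_k,f_l'\ra^2\le C\eps^{-1}\|\cG_n-\cG\|_{HS}^2 .
\]
Thus $\delta(x)=\|\phi^n(x)-\phi(x)\|_{L^2(\bP)}$ satisfies $\|\delta\|_2\le C\eps^{-1/2}h^{1/24}$. Both fields have pointwise variance at most $C\eps^{-1/2}$. Their covariances at $(x,y)$ therefore differ by at most $C\eps^{-1/4}(\delta(x)+\delta(y))$.

Let $U_1$ and $U_2$ be the values of $V_\eps(\cdot)-\int_\nn g\,\cdot$ for $\phi^n$ and $\phi$, respectively. Each is a sum of integrals of monomials in the field and its covariance. If a covariance is counted as two factors, each monomial has at most eight factors. We replace the factors one at a time, and then replace the measure and $b$. This gives
\[
\|U_1-U_2\|_{L^2(\bP)}\le C\eps^{-7/4}\|\delta\|_2+C\eps^{-2}h\le C\eps^{-3}h^{1/24}.
\]
We have $0\le\beta_\eps\le C\eps^{-a}$ by Lemma \ref{basic}(ii), whose proof also applies on $\nn$. So Young's inequality gives $U_i\ge-C/\eps$. Also $\bE e^{-U_i}\ge1$, because $\bE U_i=0$. The probability measure $\bP_i\propto e^{-U_i}\bP$ thus has density at most $e^{C/\eps}$. By Jensen's inequality and \eqref{hyper} with $q=2/\eps$,
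\[
\big|\log\bE e^{-U_1}-\log\bE e^{-U_2}\big|\le\max_i\|U_1-U_2\|_{L^1(\bP_i)}\le e^{C/(\eps q)}\|U_1-U_2\|_{L^q(\bP)}\le C\eps^{-5}h^{1/24}.
\]
The proposition follows by applying this to $g$ and to $0$.
\end{proof}

\subsection{The renormalized variational problem}\label{sec33}
We now work on any network satisfying Assumption \ref{heat}.

The symbol $\Xi$ denotes a nonnegative random variable that does not depend on the control and satisfies $\bE\Xi^q\le C(q,\Lambda)$ for every $q$. It may change from line to line. It may also depend on parameters such as $s$, $\eps$ or $x$, but its moment bounds may not. By Minkowski's inequality, bounds of this form can be integrated over the parameters. For example, $|W_s^{:k:}(x)|\le\Xi s^{-k/4}$ by \eqref{hyper}, and the same bound follows in each $L^q(m)$ with $q<\infty$.

We first split the Wick square.

\begin{lem}\label{split}
For $0<\theta\le1$ there are martingales $M$ and $N$, starting from zero, with $W_s^{:2:}=M_s+N_s$ and
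\[
\|M_s\|_\infty\le C\theta s^{-1/2-a},\qquad|N_s(x)|\le\Xi,\qquad|N_{s'}(x)-N_s(x)|\le\Xi s\quad(s'\le s).
\]
The constant $C$ is absolute. The moments of $\Xi$ depend on $\theta$.
\end{lem}

\begin{proof}
Let $s_k=2^{1-k}$. For $k\ge1$ define, pointwise in $x$,
\[
D_k=W_{s_k}^{:2:}-W_{s_{k-1}}^{:2:},\qquad D_k'=D_k\mathbf 1\{|D_k|\le\theta s_k^{-1/2-a}\},\qquad\tilde D_k=D'_k-\bE[D'_k\mid\cF_{s_{k-1}}].
\]
Put $M_s=\sum_k\bE[\tilde D_k\mid\cF_s]$. Only the terms with $s_k>s/2$ can be nonzero, which gives the first bound. Since $|D_k|\le\Xi s_k^{-1/2}$, Markov's inequality for a high moment gives $\|D_k-D_k'\|_{L^q(\bP)}\le C(q,\theta)s_k$. The same bound holds for $D_k-\tilde D_k$, because $\bE[D_k\mid\cF_{s_{k-1}}]=0$. Finally, $N_s=\sum_k\bE[D_k-\tilde D_k\mid\cF_s]$, and the terms with $s_k\ge s$ cancel in $N_{s'}-N_s$.
\end{proof}

The parameter $\theta$ will be fixed in Proposition \ref{remainder}, depending only on $\Lambda$. Define the cubic tree by
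\[
Y_s=4\lambda\int_s^2j_rW_r^{:3:}\ud r .
\]
By Lemma \ref{basic}(i), $|\dot Y_s(x)|\le\Xi s^{-3/4}$ and $\|\dot Y_s\|_{H^{1/4}}\le\Xi s^{-7/8}$. Hence, for $s'\le s$,
\begin{equation}\label{Ybound}
|Y_{s'}(x)-Y_s(x)|\le\Xi s^{1/4},\qquad\|Y_{s'}-Y_s\|_{H^{1/4}}\le\Xi s^{1/8},\qquad\sup_s\|Y_s\|_2\le\Xi .
\end{equation}
The counterterm $\beta$ enters through a random function and a random symmetric bilinear form:
\begin{align*}
\xi_s&=2\dot\beta_sW_s-48\lambda^2M_s\,j_sW_s^{:3:},\\
Q_s(f,f')&=\la\dot\beta_s,ff'\ra-72\lambda^2\la J_s(M_sf),J_s(M_sf')\ra .
\end{align*}
We also need norms of negative order. Fix $\varrho=225/56$ and $p=450$, so that
\[
\frac1\varrho=\frac{24}{25}\cdot\frac14+\frac1{25}\cdot\frac29,\qquad\frac1p+\frac12+\frac2\varrho=1 .
\]
For $0<\sigma\le1$ put
\[
[T]_\sigma=\sum_{t\in\{1,\frac12,\frac14,\dots\}}t^{\sigma/2}\|P_tT\|_p .
\]
The next two lemmas are proved in Appendix \ref{appB}.

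\begin{lem}\label{product}
For $0<\sigma\le1$ and any functions $T,f_1,f_2,f_3$,
\[
|\la T,f_1f_2f_3\ra|\le C[T]_\sigma\sum_{i=1}^3\|f_i\|_{H^\sigma}\prod_{k\ne i}\|f_k\|_\varrho .
\]
\end{lem}

\begin{lem}\label{stoch}
For $0<s\le2$ the following hold.
\begin{enumerate}[(i)]
\item $\|\xi_s\|_{H^{-9/10}}\le\Xi s^{-5/6}$.
\item $|Q_s(f,f')|\le\Xi s^{-1+c}\|f\|_{H^{1/4}}\|f'\|_{H^{1/4}}$, with one $\Xi$ for all $f$ and $f'$.
\item Let $T_s=W_sY_s^k$ with $k\in\{0,1,2\}$. Then $[T_s]_{3/5}\le\Xi$, and $[T_{s'}-T_s]_{3/5}\le\Xi s^c$ for $s/2\le s'\le s$.
\end{enumerate}
\end{lem}

Given a control $u$ on $[\eps,2]$ with $0<\eps\le1$, set
\begin{equation}\label{ell}
\ell_s=u_s+J_s\big(4\lambda W_s^{:3:}+12\lambda M_sZ_s\big),\qquad K_s=Z_s+Y_s .
\end{equation}
Then $K_2=0$ and
\begin{equation}\label{ODE}
\dot K_s=J_sv_s,\qquad v_s=\ell_s-12\lambda J_s\big(M_s(K_s-Y_s)\big).
\end{equation}
On $[\eps,2]$ this is a linear ODE with deterministically bounded coefficients. So $u\mapsto\ell$ is a bijection of the set of controls, and we use $\ell$ as the variable from now on. Put
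\[
L_\eps^2=\int_\eps^2\|\ell_s\|_2^2\ud s,\qquad X_\eps=1+L_\eps^2+\|Z_\eps\|_4^4 .
\]
We call $\ell$ \emph{admissible} for the cutoff $\eps$ if $\bE X_\eps<\infty$.

\begin{prop}\label{identity}
There is a number $\kappa_\eps$ such that, for every $g:\cS\to\bR$,
\begin{equation}\label{var}
\cW_\eps(g):=-\log\bE e^{-V_\eps(W_\eps)+\la g,W_\eps\ra}-\kappa_\eps=\min_\ell\big\{\mathcal J_\eps(\ell)-\bE\la g,Z_\eps\ra\big\}.
\end{equation}
The minimum is over admissible controls, and
\[
\mathcal J_\eps(\ell)=\bE\big[\tfrac12L_\eps^2+\lambda\|Z_\eps\|_4^4+\cR_\eps\big].
\]
The remainder is $\cR_\eps=I_1+\dots+I_6$, where
\begin{align*}
I_1&=\int_\eps^2Q_s(Z_\eps,Z_\eps)\ud s,&
I_2&=72\lambda^2\int_\eps^2\big(\|J_s(M_sZ_\eps)\|_2^2-\|J_s(M_sZ_s)\|_2^2\big)\ud s,\\
I_3&=\int_\eps^2\la\xi_s,K_s\ra\ud s,&
I_4&=2\int_\eps^2\la(\beta_s+b)W_s,\dot K_s\ra\ud s,\\
I_5&=\la6\lambda N_\eps+b,Z_\eps^2\ra,&
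I_6&=4\lambda\big(\la W_\eps,K_\eps^3\ra-3\la W_\eps Y_\eps,K_\eps^2\ra+3\la W_\eps Y_\eps^2,K_\eps\ra\big).
\end{align*}
\end{prop}

\begin{proof}
We apply Theorem \ref{BDthm} to $U=V_\eps-\la g,\cdot\ra$. The optimal control is admissible, since $\Phi_\eps$ then has moments of all orders. For any admissible control, the binomial formula for Wick powers gives
\[
\bE V_\eps(\Phi_\eps)=\bE\big[4\lambda\la W^{:3:},Z\ra+6\lambda\la M+N,Z^2\ra+4\lambda\la W,Z^3\ra+\lambda\|Z\|_4^4+\la\beta+b,2WZ+Z^2\ra\big],
\]
with all terms evaluated at $\eps$.

If $H$ is a martingale and $F$ is adapted and absolutely continuous with $F_2=0$, then conditioning gives
\begin{equation}\label{mart}
\bE\la H_\eps,F_\eps\ra=\bE\int_\eps^2\la H_s,\dot F_s\ra\ud s .
\end{equation}
We use this for the pairs $(W^{:3:},Z)$, $(M,Z^2)$ and $(W,(\beta+b)Z)$. The required integrability holds because $u$ has finite energy and $M$ is bounded on $[\eps,2]$. The first two pairs and \eqref{ell} give
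\begin{multline*}
\bE\Big[4\lambda\la W_\eps^{:3:},Z_\eps\ra+6\lambda\la M_\eps,Z_\eps^2\ra+\frac12\int_\eps^2\|u_s\|_2^2\ud s\Big]\\
=\frac12\bE L_\eps^2-\lambda^2\,\bE\int_\eps^2\Big(8\|J_sW_s^{:3:}\|_2^2+48\la M_s\,j_sW_s^{:3:},Z_s\ra+72\|J_s(M_sZ_s)\|_2^2\Big)\ud s .
\end{multline*}
The third pair gives
\[
2\bE\la(\beta_\eps+b)W_\eps,Z_\eps\ra=2\bE\int_\eps^2\big(\la\dot\beta_sW_s,Z_s\ra+\la(\beta_s+b)W_s,\dot Z_s\ra\big)\ud s .
\]
The term with coefficient $72$ and the term $\la\beta_\eps,Z_\eps^2\ra=\int_\eps^2\la\dot\beta_s,Z_\eps^2\ra\ud s$ add up to $I_1+I_2$. In the integrals that are linear in $Z$ or $\dot Z$, and in $\la W_\eps,Z_\eps^3\ra$, we substitute $Z=K-Y$. The terms containing $K$ are $I_3$, $I_4$ and $I_6$. The terms that depend on neither $\ell$ nor $g$ have finite expectation, and their total defines $\kappa_\eps$.
\end{proof}

The value of $\kappa_\eps$ is never needed, because
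\begin{equation}\label{LW}
\log\cL_\eps(g)=\cW_\eps(0)-\cW_\eps(g).
\end{equation}

\subsection{Stability and uniform removal of the cutoff}\label{sec34}
We first bound the shift in terms of the renormalized control.

\begin{lem}\label{Kbound}
Let $L=L_\eps$, $\eps\le s'\le s\le2$ and $0\le\sigma\le9/10$. With $C$ and $\Xi$ independent of $\theta$,
\begin{gather}
\|Z_s\|_2\le C(L+\Xi),\qquad\|v_s-\ell_s\|_2\le C\theta s^{-1/2-a}(L+\Xi),\label{K1}\\
\|K_{s'}-K_s\|_{H^\sigma}\le Cs^{(1-\sigma)/2-a}(L+\Xi),\label{K2}\\
|Z_\eps(x)|\le C\eps^{-1/4-a}(L+\Xi).\label{K3}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{ODE}, $\|\dot K_s\|_2\le\|\ell_s\|_2+C\theta s^{-1/2-a}(\|K_s\|_2+\|Y_s\|_2)$. The coefficient is integrable on $(0,2]$. Gronwall's inequality and \eqref{Ybound} give \eqref{K1}. For the other two bounds, integrate $\dot K_r=J_rv_r$ using Lemma \ref{basic}(i), and apply the Cauchy--Schwarz inequality to the term containing $\ell_r$.
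\end{proof}

The next proposition shows that the remainder is controlled by the positive terms of $\mathcal J_\eps$, and that it depends little on the cutoff.

\begin{prop}\label{remainder}
The parameter $\theta$ can be fixed, depending only on $\Lambda$, so that the following holds. Let $\eps/2\le\eps'\le\eps\le1$ and let $\ell$ be a control on $[\eps',2]$. Put $L=L_{\eps'}$ and $X=X_\eps+X_{\eps'}$. Then
\begin{equation}\label{Rbound}
|\cR_\eps|\le\tfrac18L^2+\Xi X^{19/20},\qquad|\cR_{\eps'}-\cR_\eps|\le\eps^c\big(CL^2+\Xi X^{19/20}\big).
\end{equation}
Moreover,
\begin{equation}\label{linear}
\Big\|Z_\eps-\int_\eps^2J_s\ell_s\ud s\Big\|_2\le\tfrac1{10}L+\Xi .
\end{equation}
\end{prop}

\begin{proof}
First we treat $I_2$. By \eqref{Ybound} and \eqref{K2}, $\|Z_{s'}-Z_s\|_2\le Cs^{1/4}(L+\Xi)$ for $s'\le s$. The integrand of $I_2$ is therefore bounded by $C\theta^2s^{-3/4-2a}(L+\Xi)^2$. So $|I_2|\le C\theta^2L^2+\Xi$. Also, by \eqref{K1}, the left side of \eqref{linear} is at most $C\theta L+\Xi$. These two constants $C$ do not depend on $\theta$. We fix $\theta$ so that $C\theta^2\le1/8$ and $C\theta\le1/10$.

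When $\eps$ is replaced by $\eps'$, the term $I_2$ gains an integral over $[\eps',\eps]$, and $Z_\eps$ becomes $Z_{\eps'}$. Since $\int_\eps^2s^{-1-2a}\ud s\le C\eps^{-2a}$, both changes are at most $C\eps^{1/4-2a}(L+\Xi)^2$.

Second, we bound $K$ at the two cutoffs. For $K\in\{K_\eps,K_{\eps'}\}$ we have $\|K\|_4\le\Xi X^{1/4}$ by the definition of $X$, and $\|K\|_{H^{9/10}}\le\Xi X^{1/2}$ by \eqref{K2}. The difference $K_{\eps'}-K_\eps$ satisfies the same bounds, with an extra factor $\eps^{1/20-a}$ in the second. By interpolation and Lemma \ref{basic}(iv),
\[
\|f\|_{H^{3/5}}\le\|f\|_2^{1/3}\|f\|_{H^{9/10}}^{2/3},\qquad\|f\|_\varrho\le C\|f\|_4^{24/25}\|f\|_{H^{9/10}}^{1/25}.
\]
Together with \eqref{Ybound}, this gives at both cutoffs
\begin{equation}\label{interp}
\|K\|_{H^{3/5}}+\|Z\|_{H^{1/4}}\le\Xi X^{5/12},\qquad\|K\|_\varrho+\|Z\|_\varrho\le\Xi X^{13/50}.
\end{equation}
The differences $K_{\eps'}-K_\eps$ and $Z_{\eps'}-Z_\eps$ satisfy \eqref{interp} with an extra factor $\eps^c$.

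Third, we estimate the remaining terms. Lemma \ref{stoch}(ii) gives $|I_1|\le\Xi X^{5/6}$, and Lemma \ref{split} gives $|I_5|\le\Xi X^{1/2}$. For $I_6$ we use Lemma \ref{stoch}(iii) and Lemma \ref{product} with $\sigma=3/5$, where each $f_i$ is $K_\eps$ or $1$. This gives
\[
|I_6|\le\Xi X^{5/12+13/25}\le\Xi X^{19/20}.
\]
These three terms are multilinear in $K_\eps$, $Z_\eps$ and the coefficients $\int_\eps^2Q_s\ud s$, $6\lambda N_\eps+b$, $W_\eps Y_\eps^k$. We pass from $\eps$ to $\eps'$ one argument at a time. Each step gains a factor $\eps^c$, by the same lemmas and the difference form of \eqref{interp}.

Finally, the integrands of $I_3$ and $I_4$ do not depend on the cutoff. By Lemma \ref{stoch}(i), Lemma \ref{Kbound} and $\beta_s\le Cs^{-a}$, they are bounded by
\[
\Xi s^{-5/6}X^{1/2}\qquad\text{and}\qquad\Xi s^{-1/4-a}\|\ell_s\|_2+\Xi s^{-3/4-2a}X^{1/2}.
\]
Their integrals over $[\eps,2]$ are at most $\Xi X^{1/2}$. Their integrals over $[\eps',\eps]$ are at most $\Xi\eps^cX^{1/2}$.
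\end{proof}

\begin{thm}[Uniform removal of the cutoff]\label{UV}
Under Assumption \ref{heat}, the following hold for $0\le\eps\le1$.
\begin{enumerate}[(i)]
\item If $\|g\|_2\le\Lambda$, then $|\log\cL_\eps(g)-\log\cL_0(g)|\le C\eps^c$.
\item For every $g$, $\log\cL_\eps(g)\le C(1+\|g\|_2^{4/3})$.
\item For every $t\ge0$, $\log\cL_\eps(t\mathbf 1)\ge C^{-1}t^{4/3}-C$.
\end{enumerate}
The constant $C$ depends only on $\Lambda$, and $c>0$ is absolute.
\end{thm}

\begin{proof}
By continuity we may assume that $\eps>0$.

\emph{Step 1: stability.} Take $\eps'=\eps$ in \eqref{Rbound} and apply Young's inequality. For every admissible control,
\begin{equation}\label{coercive}
C^{-1}\bE X_\eps-C\le\mathcal J_\eps(\ell)\le C\,\bE X_\eps .
\end{equation}
By \eqref{Ybound}, \eqref{K2} and Lemma \ref{basic}(iv), we always have $\|Z_\eps\|_4\le C(L_\eps+\Xi)$. The choice $\ell=0$ therefore gives $\cW_\eps(g)\le C(1+\|g\|_2)$. On the other hand, $|\la g,Z_\eps\ra|\le C\|g\|_2X_\eps^{1/4}$, so $\cW_\eps(g)\ge-C(1+\|g\|_2^{4/3})$. With \eqref{LW}, this proves (ii). It also shows that, if $\|g\|_2\le\Lambda$, the optimal control satisfies
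\begin{equation}\label{apriori}
\bE X_\eps\le C .
\end{equation}

For (iii), let $\tau\ge0$. Take $\ell_s=\tau\mathbf 1$ for $s>1$ and $\ell_s=0$ otherwise. Then $\int_\eps^2J_s\ell_s\ud s=e^{-1/2}\tau\mathbf 1$ and $L_\eps=\tau m(\cS)^{1/2}$. By \eqref{linear} and \eqref{coercive},
\[
\cW_\eps(t\mathbf 1)\le C(1+\tau^4)-t\big(\tfrac12\tau m(\cS)-C\big).
\]
The kernel bound at time one implies $m(\cS)\ge(e\Lambda)^{-1}$. Taking $\tau$ to be a small multiple of $t^{1/3}$ proves (iii).

\emph{Step 2: pointwise moments.} From now on $\|g\|_2\le\Lambda$. Fix $x$, and let $g_\pm=g\pm\eps^{1/4+a}m_x^{-1}\mathbf 1_{\{x\}}$. By \eqref{K3}, replacing $g$ by $g_\pm$ changes the functional in \eqref{var} by at most $C(1+\bE L_\eps)$. So \eqref{coercive} gives $\cW_\eps(g_\pm)\ge-C$. For the optimal control associated with $(\eps,g)$, Theorem \ref{BDthm} gives
\[
\bE\exp\big(\pm\eps^{1/4+a}\Phi_\eps(x)\big)=\exp\big(\cW_\eps(g)-\cW_\eps(g_\pm)\big)\le C .
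\]
In particular,
\begin{equation}\label{point}
\|\Phi_\eps(x)\|_{L^{12}(\bP)}\le C\eps^{-1/4-a}.
\end{equation}

\emph{Step 3: comparison along one control.} Let $\eps/2\le\eps'\le\eps$. Write $|||\cdot|||_q$ for the norm of $L^q(\bP\otimes m)$. Suppose that a control on $[\eps',2]$ satisfies
\begin{equation}\label{good}
\bE L_{\eps'}^2\le C,\qquad\min\big(|||Z_\eps|||_4,|||Z_{\eps'}|||_4\big)\le C,\qquad|||Z_{\eps'}-Z_\eps|||_4\le C\eps^c .
\end{equation}
Then $\bE(X_\eps+X_{\eps'})\le C$, so the control is admissible for both cutoffs. By \eqref{Rbound} and H\"older's inequality, the values of
\[
\bE\big[\lambda\|Z_s\|_4^4+\cR_s-\la g,Z_s\ra\big]
\]
at $s=\eps$ and $s=\eps'$ differ by at most $C\eps^c$.

\emph{Step 4: from $\eps$ to $\eps'$.} Take the optimal control for $(\eps,g)$ and extend it by $\ell=0$ on $[\eps',\eps)$. On this interval, \eqref{ODE} and the $L^4$ contractivity of $j_s$ give
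\[
\|\dot Z_s\|_4\le\|\dot Y_s\|_4+Cs^{-1/2-a}\|Z_s\|_4 .
\]
Hence $\|Z_{\eps'}-Z_\eps\|_4\le\eps^{1/4}(\Xi+C\|Z_\eps\|_4)$. With \eqref{apriori}, this verifies \eqref{good}. Since $L_{\eps'}=L_\eps$, Step 3 gives $\cW_{\eps'}(g)\le\cW_\eps(g)+C\eps^c$.

\emph{Step 5: from $\eps'$ to $\eps$.} Now take the optimal control for $(\eps',g)$. The first two conditions in \eqref{good} follow from \eqref{apriori}. We verify the third.

Since $P_{\eps-\eps'}G_{\eps'}=G_\eps$, the Gaussian field $W_\eps-P_{\eps-\eps'}W_{\eps'}$ is independent of $W_{\eps'}$. Its law is therefore unchanged by a weight that depends only on $W_{\eps'}$. By Theorem \ref{BDthm}, the field $\Phi_\eps-P_{\eps-\eps'}\Phi_{\eps'}$ has this same Gaussian law. Its pointwise variance is at most $C\eps^{-1/2}$. Applying \eqref{point} with cutoff $\eps'$, we find that $|||\Phi_\eps|||_{12}$ and $|||\Phi_{\eps'}|||_{12}$ are at most $C\eps^{-1/4-a}$. As $K=\Phi-W+Y$, it follows that
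\[
|||K_{\eps'}-K_\eps|||_{12}\le C\eps^{-1/4-a}.
\]
On the other hand, \eqref{K2} gives $|||K_{\eps'}-K_\eps|||_2\le C\eps^{1/2-a}$. Since $\frac14=\frac25\cdot\frac12+\frac35\cdot\frac1{12}$, interpolation yields
\[
|||K_{\eps'}-K_\eps|||_4\le C\eps^{\frac15-\frac3{20}-a}=C\eps^{1/20-a}.
\]
With \eqref{Ybound}, this completes the verification of \eqref{good}. Since $L_\eps\le L_{\eps'}$, Step 3 gives $\cW_\eps(g)\le\cW_{\eps'}(g)+C\eps^c$.

We apply Steps 4 and 5 to $g$ and to $0$. By \eqref{LW}, $|\log\cL_\eps(g)-\log\cL_{\eps/2}(g)|\le C\eps^c$. Summing over the cutoffs $2^{-k}\eps$ proves (i).
\end{proof}

\subsection{Convergence of the lattice measure}\label{sec35}
We can now state and prove the main theorem.

\begin{thm}[Continuum limit]\label{main}
Let $\nn$ be a smooth closed connected Riemannian manifold of dimension two or three. Let $\lambda>0$ and let $b$ be Lipschitz.
\begin{enumerate}[(i)]
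\item As $\eps\to0$, the measures $\nu^\nn_\eps$ of Definition \ref{cutoff} converge weakly on $H^{-2}(\nn)$ to a non-Gaussian probability measure $\nu$.
\item For every lattice satisfying Assumption \ref{cloud} and every smooth $g$, the measure $\nu_n$ defined by \eqref{lattice}--\eqref{counter} satisfies
\[
\Big|\log\int e^{\int_\nn g\phi}\ud\nu_n-\log\int e^{\int_\nn g\phi}\ud\nu\Big|\le Ch^c .
\]
Here $c>0$ is absolute, and $C$ depends only on $\nn$, $\lambda$, $b$ and an upper bound for $\|g\|_2$.
\item Along every sequence of such lattices with $h\to0$, the measures $\nu_n$ converge weakly to $\nu$ on $H^{-2}(\nn)$. For all smooth $g_1,\dots,g_k$, the expectations of $\prod_{i=1}^k\int_\nn g_i\phi$ converge as well.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{sobolev}, Theorem \ref{UV} applies to all these lattices with the same $\Lambda$, which we take larger than $2\|g\|_2$. Thus
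\begin{equation}\label{latticeUV}
|\log\cL^n_\eps(g)-\log\cL^n_{\eps'}(g)|\le C\eps^c,\qquad0\le\eps'\le\eps\le1 .
\end{equation}
Choose any sequence of lattices with exact weights and $h\to0$. By Proposition \ref{fixed}, the estimate \eqref{latticeUV} passes to $\cL^\nn$ when $\eps'>0$. So do parts (ii) and (iii) of Theorem \ref{UV}. Hence $\cL^\nn(g)=\lim_{\eps\to0}\cL^\nn_\eps(g)$ exists, and $|\log\cL_\eps^\nn(g)-\log\cL^\nn(g)|\le C\eps^c$. For an arbitrary lattice we conclude that
\[
|\log\cL^n_0(g)-\log\cL^\nn(g)|\le C\eps^c+C\eps^{-5}h^{1/24}.
\]
With $\eps=h^{1/240}$, the right side is bounded by a constant times a positive power of $h$.

It remains to identify $\cL^\nn$ as the Laplace transform of a weak limit. By Theorem \ref{UV}(ii), the second moment of $\int_\nn g\phi$ is uniformly bounded for $\|g\|_2\le1$, under all the measures $\nu_n$ and $\nu_\eps^\nn$. By Weyl's law, the expectation of $\|\phi\|^2_{H^{-7/4}(\nn)}$ is then uniformly bounded. So both families are tight on $H^{-2}(\nn)$. The same exponential bound makes $\exp(\int_\nn g\phi)$ and $\prod_i\int_\nn g_i\phi$ uniformly integrable. Every limit point as $\eps\to0$ or $h\to0$ therefore has Laplace transform $\cL^\nn$. This determines the limit $\nu$ and proves the convergence statements.

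Finally, $\log\cL^\nn(t\mathbf 1)$ lies between two positive multiples of $t^{4/3}$ for large $t$. For a Gaussian measure, degenerate or not, it would be a polynomial in $t$. Hence $\nu$ is not Gaussian.
\end{proof}

\section{Examples of lattices}\label{sec4}

\subsection{Example I: the flat torus}
Let $\nn=\bR^3/\mathbb Z^3$, let $b$ be constant, and take the cubic lattice with spacing $\delta$. Then $m_i=\delta^3$, and $w_{ij}=\delta$ for nearest neighbors. The counterterm \eqref{counter} does not depend on $i$. So \eqref{lattice} is the usual lattice model of \cite{Pa,BFS,HM}, and $\nu$ is the classical $\Phi^4_3$ measure. By Theorem \ref{main}, every other sequence of point clouds with $h\to0$ has this same limit.

\subsection{Example II: random lattices}
Let $y_1,y_2,\dots$ be independent samples from a density on $\nn$ that is bounded below. The density need not be known, continuous or bounded above. A fixed ball of small radius $r$ contains none of the first $n$ points with probability at most $\exp(-nr^d/C)$. A union bound over a net and the Borel--Cantelli lemma show that, almost surely, the covering radius is at most $C(\log n/n)^{1/d}$ for all large $n$. Thus, for almost every realization, the model \eqref{weights}--\eqref{counter} converges to $\nu$ at a polynomial rate in $n$. No average over the lattices is needed, and the limit does not depend on the sampling density.

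\subsection{Example III: recovery of symmetry}
Let $b$ be constant. Each $\nu_\eps^\nn$ is invariant under the isometries of $\nn$, and hence so is $\nu$. On $S^2$, $S^3$ or $S^1\times S^2$, the lattice correlation functions therefore recover the full isometry group in the limit, even if the lattices have no symmetry. The recovery of spherical symmetry is one of the numerical tests in \cite{B18,B21}.

\section{Discussion}
We have proved that the Voronoi discretization of the $\phi^4$ model, with its own one-loop and two-loop counterterms, has a universal continuum limit in dimensions two and three. The lattice enters the proof only through a heat kernel bound and the convergence of its Green operator. Theorem \ref{UV} does not refer to a manifold, so it also applies to other weighted graphs that satisfy a three-dimensional Sobolev inequality.

Several questions are not addressed here. The exponent $c$ that we obtain is very small. Our counterterms depend on the site, and we do not know whether a constant bare mass suffices for uniformly sampled points, as in the original proposal \cite{CFL1}. The volume and the renormalized coupling are fixed, so the result does not describe the critical limit that the simulations in \cite{B18,B21} aim at. Finally, on a curved manifold we define $\nu$ by the heat kernel cutoff. We expect it to agree with the measure of \cite{BDFT} after a finite change of $b$, but we have not proved this.

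\appendix

\section{Proof of Lemma \ref{geom}}\label{appA}
Each cell $C_i$ lies in the closed ball of radius $h$ about $y_i$. We take $h_0$ much smaller than the injectivity radius. For $y$ near $y_i$, let $v_i=\exp_y^{-1}(y_i)$. The gradient of $\frac12d_\nn(\cdot,y_i)^2$ at $y$ is $-v_i$.

The face $\Gamma_{ij}$ is a compact subset of the zero set of
\[
f_{ij}=\tfrac12d_\nn(\cdot,y_i)^2-\tfrac12d_\nn(\cdot,y_j)^2 .
\]
This function is smooth near $\Gamma_{ij}$, and its gradient $v_j-v_i$ does not vanish. So $\partial C_i$ is covered by finitely many compact subsets of smooth hypersurfaces, and $C_i$ has finite perimeter.

At a point of $\Gamma_{ij}\cap\Gamma_{ik}$ with $j\ne k$, the vectors $v_i,v_j,v_k$ are distinct and have equal length. Three such points are not collinear, so $\nabla f_{ij}$ and $\nabla f_{ik}$ are linearly independent. Hence $\Gamma_{ij}\cap\Gamma_{ik}$ has zero $(d-1)$-dimensional measure. Near any point of $\Gamma_{ij}$ that lies in no third cell, $C_i$ is the set $\{f_{ij}\le0\}$. Its outward normal there is
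\[
\mathbf n_{ij}=\frac{v_j-v_i}{|v_j-v_i|}.
\]

In normal coordinates at $y$, the metric is Euclidean up to a factor $1+O(h^2)$ on the ball of radius $3h$. Therefore $|v_j-v_i|=d_{ij}(1+O(h^2))$, however small $d_{ij}$ is. Since $|v_i|=|v_j|$ on $\Gamma_{ij}$, we have $-v_i\cdot\mathbf n_{ij}=\frac12|v_j-v_i|$. The Gauss--Green formula gives
\[
\sum_j\int_{\Gamma_{ij}}\tfrac12|v_j-v_i|=\int_{C_i}\Delta\big(\tfrac12d_\nn(\cdot,y_i)^2\big)\le(d+1)|C_i|,
\]
which proves \eqref{diamond}.

Finally, integrate the gradient of $\psi\circ\exp_y$ along the segment from $v_i$ to $v_j$. The segment lies in the ball of radius $h$, so
\[
\psi(y_j)-\psi(y_i)=\nabla\psi(y)\cdot(v_j-v_i)+O\big(h|v_j-v_i|\,\|\psi\|_{C^2}\big).
\]
Division by $d_{ij}$ gives \eqref{normal}. \qed

\section{Proofs of Lemma \ref{product} and Lemma \ref{stoch}}\label{appB}

\begin{proof}[Proof of Lemma \ref{product}]
Let $F=f_1f_2f_3$, and let $S$ be the sum over $i$ in the statement. The exponent conjugate to $p$ satisfies $1/p'=1/2+2/\varrho$. So H\"older's inequality gives $\|F\|_{p'}\le S$. For $t\le1$,
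\[
(1-P_t)F(x)=(1-e^{-t})F(x)+\int P_t(x,y)\big(F(x)-F(y)\big)\ud y .
\]
By Jensen's inequality, the $L^{p'}$ norm of the integral is at most the $L^{p'}$ norm of $F(x)-F(y)$ for the measure $P_t(x,y)\ud x\ud y$. Both marginals of this measure are at most $m$. Write $F(x)-F(y)$ as a sum of three products, each containing one difference $f_i(x)-f_i(y)$. H\"older's inequality and Lemma \ref{basic}(v) give
\[
\|(1-P_t)F\|_{p'}\le Ct^{\sigma/2}S .
\]
The lemma now follows from the telescoping identity
\[
\la T,F\ra=\la P_2T,F\ra+\sum_{t\in\{1,\frac12,\dots\}}\la P_tT,(1-P_t)F\ra .\qedhere
\]
\end{proof}

The Gaussian estimates rest on one bound for Wick monomials.

\begin{lem}\label{variance}
Let $k=k_1+k_2\in\{2,3,4,5\}$. Let $\omega$ be a deterministic kernel with $|\omega(x,y)|\le j_s(x,y)|f(x)|$. Then
\[
\bE\Big(\iint\omega(x,y)\,\wick{W_s(x)^{k_1}W_s(y)^{k_2}}\ud x\ud y\Big)^2\le C\|f\|_2^2\,\sup_x\int G_s(x,y)^k\ud y .
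\]
\end{lem}

\begin{proof}
By Wick's theorem, the covariance of the monomials at $(x,y)$ and $(x',y')$ is a sum of $k!$ products. Each has $k$ factors $G_s(z,z')$ with $z\in\{x,y\}$ and $z'\in\{x',y'\}$. Each product is at most $\sum_{z,z'}G_s(z,z')^k$. The two marginals of $|\omega|$ are at most $|f|$ and $j_s|f|$. With $\tilde f=|f|+j_s|f|$, the second moment is therefore at most
\[
k!\iint\tilde f(z)\,G_s(z,z')^k\,\tilde f(z')\ud z\ud z' .
\]
Schur's test and $\|\tilde f\|_2\le2\|f\|_2$ finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stoch}]
Put $q_s(x,y)=j_s(x,y)G_s(x,y)^2$. Then
\[
0\le q_s\le Cs^{-1}j_s,\qquad\dot\beta_s(x)=144\lambda^2\int q_s(x,y)\ud y\le Cs^{-1}.
\]
Define the symmetric operator $\mathcal D_sf(x)=\int q_s(x,y)(f(x)-f(y))\ud y$. By Lemma \ref{basic}(v), for $\sigma,\sigma'\in[0,1]$,
\begin{equation}\label{Dbound}
\begin{aligned}
|\la\mathcal D_sf,f'\ra|&=\frac12\Big|\iint q_s(x,y)\big(f(x)-f(y)\big)\big(f'(x)-f'(y)\big)\ud x\ud y\Big|\\
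&\le Cs^{-1+(\sigma+\sigma')/2}\|f\|_{H^\sigma}\|f'\|_{H^{\sigma'}} .
\end{aligned}
\end{equation}
Below, \eqref{hyper} is used to pass from second moments of Gaussian polynomials to all moments.

\emph{Proof of (i).} Let $\xi'_s$ be defined like $\xi_s$, with $W_s^{:2:}$ in place of $M_s$. Lemma \ref{split} gives $\|\xi_s-\xi_s'\|_2\le\Xi s^{-3/4}$. Omitting the index $s$, we have
\[
W^{:2:}(x)W^{:3:}(y)=\wick{W(x)^2W(y)^3}+6G(x,y)\,\wick{W(x)W(y)^2}+6G(x,y)^2W(y).
\]
Fix a deterministic $f$. By Lemma \ref{variance} and Lemma \ref{basic}(ii), the first two terms contribute at most $Cs^{-1-a}\|f\|_2^2$ to $\bE\la\xi_s',f\ra^2$. The last term combines with the counterterm $2\dot\beta_sW_s$ to give $288\lambda^2\la W_s,\mathcal D_sf\ra$. Since $G_s\le A^{-1}$ as operators, \eqref{Dbound} with $\sigma=0$ and $\sigma'=1$ gives
\[
\bE\la W_s,\mathcal D_sf\ra^2\le\|\mathcal D_sf\|_{H^{-1}}^2\le Cs^{-1}\|f\|_2^2 .
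\]
Thus $\bE\la\xi_s',f\ra^2\le Cs^{-1-a}\|f\|_2^2$.

We apply this bound to the eigenfunctions of $A$ with eigenvalues $\alpha_k\le2/s$. For the other modes we use the trivial bound $\bE\|\xi'_s\|_2^2\le Cs^{-5/2}$. By Lemma \ref{basic}(iii),
\[
\bE\|\xi_s'\|_{H^{-9/10}}^2\le Cs^{-1-a}\sum_{\alpha_k\le2/s}\alpha_k^{-9/10}+Cs^{9/10-5/2}\le Cs^{-8/5-a}.
\]
Since $8/5+a<5/3$, this proves (i).

\emph{Proof of (ii).} Let $R=(2/s)^{1/8}$, and let $\Pi$ be the spectral projection of $A$ on $[1,R]$. By Lemma \ref{split}, we have the deterministic bound $|Q_s(f,f')|\le Cs^{-1-2a}\|f\|_2\|f'\|_2$. Also $\|(1-\Pi)f\|_2\le R^{-1/8}\|f\|_{H^{1/4}}$. Hence
\begin{equation}\label{high}
|Q_s(f,f')-Q_s(\Pi f,\Pi f')|\le Cs^{-1-2a+1/64}\|f\|_{H^{1/4}}\|f'\|_{H^{1/4}} .
\end{equation}
Note that $2a<1/64$.

Now let $f$ and $f'$ be normalized eigenfunctions in the range of $\Pi$. They are bounded by $CR^{3/4}$. Replacing $M_s$ by $W_s^{:2:}$ in $Q_s(f,f')$ costs at most $\Xi s^{-1/2}R^{3/2}$, by Lemma \ref{split}. Next we use
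\[
W^{:2:}(x)W^{:2:}(y)=\wick{W(x)^2W(y)^2}+4G(x,y)\,\wick{W(x)W(y)}+2G(x,y)^2 .
\]
By Lemma \ref{variance} and Lemma \ref{basic}(ii), the first two terms contribute at most $\Xi s^{-1/2}R^{3/4}$. The last term combines with the counterterm to give $144\lambda^2\la\mathcal D_sf,f'\ra$. This is at most $CR$ in absolute value, by \eqref{Dbound} with $\sigma=\sigma'=1$.

So each matrix entry of $Q_s$ on the range of $\Pi$ is at most $\Xi s^{-1/2}R^{3/2}$. This range has dimension at most $CR^{3/2}$. The Hilbert--Schmidt norm of the matrix is therefore at most $\Xi s^{-1/2}R^3\le\Xi s^{-7/8}$. Together with \eqref{high}, this proves (ii).

\emph{Proof of (iii).} Since $T_2=0$, the bound on $[T_s]_{3/5}$ follows by summing the bounds on dyadic increments. For $s/2\le s'\le s$, It\^o's formula gives
\[
T_{s'}-T_s=H+k\int_{s'}^s\zeta_rY_r^{k-1}\ud r,\qquad H=\int_{s'}^sY_r^k\ud W_r,\qquad\zeta_r=W_r\dot Y_r .
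\]
The second term is absent if $k=0$.

The quadratic variation of $H(x)$ is $\int_{s'}^sY_r(x)^{2k}j_r(x,x)\ud r\le\Xi s^{-1/2}$. That of $P_tH(x)$ is at most $\int_{s'}^s\|P_t(x,\cdot)Y_r^k\|_2^2\ud r\le\Xi st^{-3/2}$. By the Burkholder--Davis--Gundy inequality,
\[
\|P_tH\|_p\le\Xi\min\big(s^{-1/4},\,s^{1/2}t^{-3/4}\big).
\]
Splitting the dyadic sum at $t=s$ gives $[H]_{3/5}\le\Xi s^{1/20}$.

For the other term, $|\zeta_r(x)|\le\Xi r^{-1}$. Moreover,
\[
W(x)W^{:3:}(y)=\wick{W(x)W(y)^3}+3G(x,y)\,\wick{W(y)^2}.
\]
So Lemma \ref{variance}, with $f=P_t(x,\cdot)$, gives $|P_t\zeta_r(x)|\le\Xi r^{-1/2}t^{-3/4}$. Splitting the dyadic sum at $t=r^{1/3}$, we obtain
\[
[\zeta_r]_{3/5}\le[\zeta_r]_{1/4}\le\Xi r^{-1+1/24}.
\]
Integration in $r$ settles the case $k=1$.

For $k=2$, apply Lemma \ref{product} with $\sigma=1/4$, $T=\zeta_r$ and $(f_1,f_2,f_3)=(Y_r,P_t(x,\cdot),1)$. The $H^{1/4}$ and $L^\varrho$ norms of $P_t(x,\cdot)$ are at most $Ct^{-2}$. Those of $Y_r$ are at most $\Xi$, by \eqref{Ybound}. Together with the trivial bound, this gives
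\[
\|P_t(\zeta_rY_r)\|_p\le\Xi r^{-1}\min\big(1,\,r^{1/24}t^{-2}\big).
\]
Splitting the dyadic sum at $t=r^{1/48}$ gives $[\zeta_rY_r]_{3/5}\le\Xi r^{-1+1/160}$. Integration over $r\in[s',s]$ completes the proof.
\end{proof}

\end{document}
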